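# Varieties with no smooth birational model in twice their dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 2$ we exhibit complex projective $n$-folds which are not birational to any smooth subvariety of $\mathbf P^{2n}$. Products of very general curves of large genus are examples, and so are very general complete intersections of large degrees and codimension $c>n$. Thus the classical embedding bound $2n+1$ cannot be lowered by changing the birational model. More precisely, any smooth model of degree $d$ of these varieties has almost $d^2/2$ apparent double points. For a very general complete intersection of large degrees and any codimension $c$, the smallest projective space containing a smooth model has dimension $\min\{n+c,2n+1\}$.

## 0. Introduction.

A classical projection argument embeds any smooth complex projective $n$-fold in $\mathbf P^{2n+1}$. In general $\mathbf P^{2n}$ is too small: by Van de Ven [V], it contains no abelian $n$-fold when $n\ge3$. The obstruction is the self-intersection formula, whose terms change under blowing up. So it leaves the following question open.

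*Is every variety of dimension $n$ birational to a smooth subvariety of $\mathbf P^{2n}$?*

For $\mathbf P^{2n-1}$ there are birational obstructions, since its smooth $n$-folds are simply connected [La] and carry no symmetric differentials [S2]. Neither restriction holds in $\mathbf P^{2n}$.

The answer is negative for curves, by the genus formula. It is negative for surfaces too, because smooth surfaces in $\mathbf P^4$ not of general type are bounded [EP]. For $n\geq 3$ a negative answer would follow from the conjectured boundedness of smooth $n$-folds not of general type in $\mathbf P^N$, $N\le 2n$ (see [IT]). This conjecture holds for $N\le 2n-2$ [S1] and for threefolds in $\mathbf P^5$ [BOSS], but it is open already for threefolds in $\mathbf P^6$ (see [AT]). To our knowledge, the question has not been answered for any $n\ge3$.

Here we answer it in all dimensions, without proving the boundedness conjecture. Our examples are of general type, and the result applies to an arbitrary ambient variety.

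Let $V\subset\mathbf P^r$ be a smooth irreducible projective variety of dimension $2n$. An *immersed model* of an $n$-fold $Y$ in $V$ is a morphism $f:X\to V$, where $X$ is smooth, projective and birational to $Y$, the differential $df$ is everywhere injective, and $f$ is birational onto its image. Its *degree* is $d=\deg f(X)$, and its *normal bundle* is $N_f=f^*T_V/T_X$.

**Theorem 0.1.** *Let $V\subset \mathbf P^r$ be as above, with $n\ge2$, and fix $\epsilon>0$. There is an integer $a_0$, depending only on $V\subset\mathbf P^r$ and $\epsilon$, with the following property. Assume that one of these hypotheses holds.*

*(A) $Y=C_1\times\dots\times C_n$, where $(C_1,\dots,C_n)$ is a very general $n$-tuple of curves of genera $g_i\ge a_0$.*

*(B) $Y\subset\mathbf P^{n+c}$ is a very general complete intersection of type $(a_1,\dots,a_c)$, with $c>n$ and all $a_i\ge a_0$.*

*Then every immersed model of $Y$ in $V$ satisfies*
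$$c_n(N_f)<\epsilon d^2. \tag{0.1.1}$$

Taking $V=\mathbf P^{2n}$, we obtain:

**Corollary 0.2.** *Fix $n\geq 2$ and $0<\epsilon\le1$, and let $Y$ be as in (A) or (B), with $a_0=a_0(n,\epsilon)$. Then $Y$ is not birational to any smooth subvariety of $\mathbf P^{2n}$. Any smooth subvariety of degree $d$ in $\mathbf P^{2n+1}$ which is birational to $Y$ has more than $(1-\epsilon)d^2/2$ apparent double points.*

The condition $c>n$ in (B) is clearly necessary. We can also treat the remaining codimensions.

**Corollary 0.3.** *Let $Y\subset\mathbf P^{n+c}$ be a very general complete intersection of dimension $n\ge2$ and codimension $c\ge1$, whose degrees exceed a constant depending only on $n$. The least $N$ such that $Y$ is birational to a smooth subvariety of $\mathbf P^N$ is $\min\{n+c,\,2n+1\}$.*

Theorem 0.1 excludes smooth models in many other ambient varieties. Suppose that all algebraic classes in $H^{2n}(V,\mathbf C)$ are proportional, or that $n$ is even and $b_{2i}(V)=1$ for $i<n$. Then $c_n(N_{X,V})\ge d^2/\deg V$ for every smooth $n$-fold $X\subset V$ (see [BCD], proof of Theorem 4.1). Hence $V$ contains no smooth model of $Y$ once $a_0$ is large.

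The proof has two steps. In Section 1 we show that a model violating (0.1.1) either carries symmetric differentials with a very negative twist, or lies on a hypersurface section of $V$ of low degree. We compare $c_n(N_f)$ with the Chern classes of a globally generated twist of the normal bundle, as in [S1], [IT] and [BCD]. To bound those classes with no assumption on $K_X$, we use the converse to Bézout's inequality of Chardin–Philippon [CP] and Walsh [W]. The symmetric differentials come from Siu's inequality, which was used in this way for complete intersections in [B].

For our varieties the first alternative is impossible. In Section 2 we let the model move with $Y$. Keeping the hypersurface fixed imposes few conditions, and inside it the model has codimension $n-1$. So a normal field vanishing at a general point vanishes along a curve, and the corresponding deformation of $Y$ is trivial along that curve. In Sections 3 and 4 we show that this cannot happen for so many deformations. The corollaries are proved in Section 5.

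Since the argument needs very general moduli, it gives no example over $\overline{\mathbf Q}$. We also do not know whether $C\times\mathbf P^{n-1}$ is an example when $n\ge3$ and $C$ has large genus.

### Notation.

We work over $\mathbf C$. *Very general* means outside a countable union of proper closed subsets of the parameter space. We write $\sigma_i$ for the $i$-th elementary symmetric function, and $\rho(s)$ for the Hilbert function of $V$.

Let $X$ be a smooth projective $n$-fold and $f:X\to\mathbf P^r$ a morphism with everywhere injective differential. Put $H=f^*\mathcal O(1)$ and $e=r-n$. The bundle $\mathcal P_X$ of first principal parts of $H$ is a quotient of $\mathcal O_X^{r+1}$, and fits in the sequence
$$0\to\Omega_X(H)\to\mathcal P_X\to\mathcal O_X(H)\to0. \tag{0.4}$$
The bundle $E_X=\mathcal O_X^{r+1}/\mathcal P_X^*$ is the normal bundle in $\mathbf P^r$ twisted by $-H$. It is globally generated of rank $e$.

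Let $Z\subset X\times\mathbf P^r$ be the $2n$-fold of pairs $(x,p)$ such that $p$ lies in the projective tangent space at $x$. Let $h$ be the hyperplane class from the second factor. Then $\mathcal O_Z(mh)$ has direct image $S^m\mathcal P_X$ on $X$, and $[Z]=\sum c_i(E_X)h^{e-i}$. We put
$$\omega_i=c_i(E_X)\cdot H^{n-i}=Z\cdot h^{n+i}H^{n-i},\qquad 0\le i\le n .$$
Since $c(E_X)=c(\mathcal P_X^*)^{-1}$, these non-negative numbers depend only on the pair $(X,H)$.

If $f:X\to V$ is an immersed model, a form $\psi$ of degree $s$ vanishing on $f(X)$ induces a map $d\psi:N_f\to\mathcal O_X(sH)$. We denote by $s(f)$ the least degree of such a form with $d\psi\ne0$.

## 1. Hypersurfaces containing an immersed model.

The aim of this section is the following result.

**Theorem 1.1.** *There is an integer $C$, depending only on $V\subset\mathbf P^r$ and $\epsilon$, with the following property. Let $f:X\to V$ be an immersed model with $c_n(N_f)\ge\epsilon d^2$. Let $\tau\ge1$ be an integer such that*
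$$H^0(X,S^j\Omega_X(-j\tau H))=0\quad\text{for all } j\ge1. \tag{1.1.1}$$
*Then $s(f)\le C\tau$.*

The proof rests on three lemmas. The first is a standard form of Bézout's inequality.

**Lemma 1.2.** *Let $D_1,\dots,D_t$ be nef line bundles on an irreducible projective variety $M$, each with a given section. Let $W$ be an irreducible component of codimension $t$ of the common zero locus of these sections. If $A$ is a product of $\dim W$ nef classes, then $W\cdot A\le D_1\cdots D_t\cdot A$.*

*Proof.* Put $W_0=M$. Let $W_i$ be a component containing $W$ of the zero locus of the $i$-th section on $W_{i-1}$. Then $W_t=W$, so the dimension drops by exactly one at each step. Hence $D_i\cdot W_{i-1}-W_i$ is effective. Intersect it with $D_{i+1}\cdots D_t\cdot A$ and sum over $i$. $\square$

**Lemma 1.3.** *There is a constant $C_r$ with the following property. Let $W\subset\mathbf P^r$ be irreducible, of codimension $e\geq 1$ and degree $d$. Then there are forms $\psi_1,\dots,\psi_e$ vanishing on $W$, with independent differentials at its general point, such that $\prod\deg\psi_i\le C_rd$.*

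*Proof.* Work in an affine chart meeting $W$. By [W], Theorem 1.3, $W$ is an irreducible component of the zero locus of polynomials $\varphi_1,\dots,\varphi_e$ whose degrees $\delta_1\le\dots\le\delta_e$ satisfy $\prod\delta_i\le C_r'd$. We must make this intersection generically reduced along $W$.

Let $(\mathcal O,\mathfrak m)$ be the local ring of affine space at the generic point of $W$. Let $\ell$ be the length of $\mathcal O/(\varphi_1,\dots,\varphi_e)$. The refined Bézout theorem ([F], §12.3) gives $\ell d\le\prod\delta_i$. So $\ell\le C'_r$, and $\mathfrak m^\ell\subset(\varphi_1,\dots,\varphi_e)$.

Suppose that $\psi_1,\dots,\psi_{i-1}$ have been constructed. Near the general point of $W$ they define a smooth variety $W'$. We claim that some $\varphi_j$ with $j\le i$, restricted to $W'$, has order at most $\ell$ along $W$. Otherwise
$$\mathfrak m^\ell\subset(\psi_1,\dots,\psi_{i-1},\varphi_{i+1},\dots,\varphi_e)+\mathfrak m^{\ell+1}.$$
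By Nakayama's lemma, an ideal with $e-1$ generators would then be $\mathfrak m$-primary, whereas $\dim\mathcal O=e$.

Number the coordinates so that the Jacobian of $\psi_1,\dots,\psi_{i-1}$ with respect to $x_1,\dots,x_{i-1}$ is a unit in $\mathcal O$. The derivations
$$\varphi\mapsto\frac{\partial(\psi_1,\dots,\psi_{i-1},\varphi)}{\partial(x_1,\dots,x_{i-1},x_l)},\qquad i\le l\le r,$$
are tangent to $W'$ and span its tangent space at the general point of $W$. They raise degrees by at most $\sum_{j<i}\deg\psi_j$. If $\varphi|_{W'}$ has finite order $\mu\ge2$ along $W$, one of them lowers the order to exactly $\mu-1$.

Applying at most $\ell-1$ of these derivations to $\varphi_j$, we get a polynomial $\psi_i$ of order one. It vanishes on $W$, its differential is independent of the previous ones, and
$$\deg\psi_i\le\delta_i+(\ell-1)\sum_{j<i}\deg\psi_j .$$
By induction $\deg\psi_i\le i\,\ell^{\,i-1}\delta_i$. Homogenizing gives the required forms. $\square$

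**Lemma 1.4.** *Let $f:X\to\mathbf P^r$ be as in the Notation, and let $\tau\ge0$ be an integer.*

*(i) If $\tau\ge1$ and $\omega_n>2n(\tau+1)\omega_{n-1}$, then $S^j\Omega_X(-j\tau H)$ has a nonzero section for some $j\ge1$.*

*(ii) If $S^j\Omega_X(-j\tau H)$ has a nonzero section for some $j\ge1$, then $\omega_i\ge(\tau+1)\omega_{i-1}$ for $1\le i\le n$.*

*Proof.* (i) The classes $h$ and $H$ are nef on $Z$, with $h^{2n}=\omega_n$ and $h^{2n-1}H=\omega_{n-1}$. By Siu's inequality ([L], Theorem 2.2.15), $h-(\tau+1)H$ is big. Hence $S^m\mathcal P_X(-m(\tau+1)H)$ has a nonzero section for some $m\ge1$.

By (0.4), this bundle is filtered with quotients $S^j\Omega_X(-m\tau H)$, $0\le j\le m$. One of these has a nonzero section, and $j\ne0$ because $H$ is ample. Multiply it by a nonzero section of $(m-j)\tau H$.

(ii) Since $S^j\Omega_X(jH)\subset S^j\mathcal P_X$, the class $j(h-(\tau+1)H)$ is effective on $Z$. Intersect it with $h^{n+i-1}H^{n-i}$. $\square$

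*Proof of Theorem 1.1.* Put $\omega=\omega_0+\dots+\omega_{n-1}$. The constants $C_1,C_2$ below depend only on $V\subset\mathbf P^r$.

From the sequence $0\to N_f(-H)\to E_X\to f^*E_V\to0$ we get $c(N_f(-H))=c(E_X)\,c(f^*\mathcal P_V^*)$. Therefore
$$c_n(N_f)=\sum_{i+j\le n}(-1)^j\,c_i(E_X)\,c_j(f^*\mathcal P_V)\,H^{n-i-j}.$$
The class $c_i(E_X)H^{n-i-j}$ is represented by an effective $j$-cycle. On such a cycle a globally generated bundle satisfies $0\le c_j\le c_1^j$, by positivity of Schur polynomials ([F], Example 12.1.7). Choose $\gamma>0$ such that $\mathcal O_V(\gamma)\otimes(\det\mathcal P_V)^{-1}$ is nef. The term with indices $(i,j)$ then has absolute value at most $\gamma^j\omega_i$. Thus $c_n(N_f)\le\omega_n+C_1\omega$.

By (1.1.1) and Lemma 1.4(i), we have $\omega_n\le 4n\tau\,\omega_{n-1}$. Hence
$$\epsilon d^2\le(4n+C_1)\,\tau\,\omega. \tag{1.1.2}$$

Next apply Lemma 1.3 to $f(X)$, and order the resulting forms so that their degrees satisfy $\delta_1\le\dots\le\delta_e$. The conormal spaces of $V$ have dimension $e-n$. So one of $\psi_1,\dots,\psi_{e-n+1}$ has nonzero differential on $N_f$, and
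$$s(f)\le\delta_{e-n+1}.$$

The polar form $\sum_l p_l\,(\partial\psi_j/\partial x_l)(f(x))$ is a section of $(\delta_j-1)H+h$ on $X\times\mathbf P^r$. Over a dense open subset of $X$, the common zero locus of these $e$ sections is $Z$. So $Z$ is a component of that locus, and Lemma 1.2 gives, for $i<n$,
$$\omega_i\le d\,\sigma_i(\delta_1-1,\dots,\delta_e-1)\le 2^e d\,\delta_{e-n+2}\cdots\delta_e\le \frac{2^eC_r\,d^2}{\delta_{e-n+1}} .$$
Hence $\omega\le C_2d^2/s(f)$. Together with (1.1.2), this proves the theorem. $\square$

## 2. Moving a model inside a hypersurface.

Let $Y$ be smooth and projective, and let $y\in Y$. We say that a class $\kappa\in H^1(Y,T_Y)$ *dies at $y$* if there is a nonconstant morphism $\nu:\Gamma\to Y$ from a smooth connected projective curve, with $y\in\nu(\Gamma)$, such that $\nu^*\kappa=0$ in $H^1(\Gamma,\nu^*T_Y)$.

**Proposition 2.1.** *Let $\mathcal Y\to B$ be a smooth projective family of $n$-folds containing no rational curves, with $B$ smooth and irreducible. Denote its Kodaira–Spencer map by $\kappa$, and fix an integer $s\ge1$. Suppose that the points $p\in B$ for which $Y_p$ has an immersed model in $V$ with $s(f)\le s$ are not contained in a countable union of proper closed subsets.*

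*Then there are a point $p\in B$ and a subspace $U\subset T_pB$ of codimension at most $\rho(s)$ with the following property. For general $y\in Y_p$ there is a subspace $U_y\subset U$, of codimension at most $n-1$ in $U$, such that $\kappa(\xi)$ dies at $y$ for every $\xi\in U_y$.*

*Proof.* Let $f:X\to V$ be an immersed model of $Y_p$ with $s(f)\le s$. The birational map $\pi:X\dashrightarrow Y_p$ is a morphism, because $Y_p$ contains no rational curves. Multiplying by a power of a general linear form if necessary, we find a form $\psi$ of degree exactly $s$ which vanishes on $f(X)$ and has $d\psi\neq0$ on $N_f$. We regard $\psi$ as an element of the degree $s$ part $R_s$ of the coordinate ring of $V$.

By the theory of Hilbert schemes, the data $(p,X,\pi,f,\psi)$ are parametrized by countably many irreducible varieties. By hypothesis one of them, say $T$, dominates $B$. So we have a smooth projective family $\mathcal X\to T$ and morphisms
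$$\beta:T\to B,\qquad \Pi:\mathcal X\to\mathcal Y,\qquad F:\mathcal X\to V,\qquad \Psi:T\to R_s,$$
which give such data at every point of $T$. Choose a smooth point $t\in T$ at which $d\beta$ is surjective, and denote its data by $(p,X,\pi,f,\psi)$. Put
$$\widetilde U=\ker d\Psi\subset T_tT,\qquad U=d\beta(\widetilde U).$$
Then $U$ has codimension at most $\dim R_s=\rho(s)$.

Given $\eta\in\widetilde U$, choose local lifts $\eta_\alpha$ of $\eta$ to $T_{\mathcal X}|_X$. Their differences form a cocycle with values in $T_X$. Its image under $d\pi$ represents $\pi^*\kappa(d\beta(\eta))$, because the $d\Pi(\eta_\alpha)$ are local lifts of $d\beta(\eta)$.

Modulo $T_X$, the sections $dF(\eta_\alpha)$ glue to a section $v_\eta\in H^0(X,N_f)$, which depends linearly on $\eta$. The form $\Psi(t')$ vanishes on $F(X_{t'})$ for all $t'\in T$. Differentiating this identity along $\eta_\alpha$, and using $d\Psi(\eta)=0$, we get
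$$d\psi(v_\eta)=0. \tag{2.1.1}$$

Let $X^\circ\subset X$ be a dense open set on which $d\psi$ is surjective and $\pi$ is an open immersion. By (2.1.1), on $X^\circ$ each $v_\eta$ is a section of the bundle $\ker d\psi$, of rank $n-1$. For $x\in X^\circ$ and $y=\pi(x)$, put
$$U_y=d\beta\big(\{\eta\in\widetilde U: v_\eta(x)=0\}\big).$$
This subspace has codimension at most $n-1$ in $U$.

Suppose that $v_\eta(x)=0$. Near $x$ the zero locus of $v_\eta$ is defined by $n-1$ equations, so it contains an irreducible curve through $x$. Let $\nu:\Gamma\to X$ be the normalization of the closure of this curve. Then $\nu^*v_\eta=0$ on all of $\Gamma$. Hence $\nu^*dF(\eta_\alpha)=df(\theta_\alpha)$ for local sections $\theta_\alpha$ of $\nu^*T_X$.

Since $df$ is injective, we get $\nu^*(\eta_\alpha-\eta_{\alpha'})=\theta_\alpha-\theta_{\alpha'}$. Therefore $(\pi\nu)^*\kappa(d\beta(\eta))=0$. The map $\pi\nu$ is nonconstant and its image contains $y$, so this class dies at $y$. $\square$

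## 3. The proof of Theorem 0.1 under the hypothesis (A).

Let $B_i$ be a dense open subset of the moduli space of curves of genus $g_i$ with symplectic level $3$ structure, on which the gonality takes its general value $\lfloor (g_i+3)/2\rfloor$. Consider the family of products over $B=\prod B_i$. At the point $p$ corresponding to $Y=\prod C_i$ we have
$$T_pB=\bigoplus_i H^1(C_i,T_{C_i}),$$
and $\kappa$ is given by pull-back along the projections.

First we check (1.1.1), with $\tau=4$, for any immersed model $f:X\to V$ of $Y$. The morphism $X\to Y$ is an isomorphism outside a subset of $Y$ of codimension at least two. The general curve $\Gamma=C_1\times\{\text{point}\}$ avoids this subset. We may therefore regard it as a curve in $X$, and these curves sweep out a dense subset.

We have $\Omega_X|_\Gamma=K_\Gamma\oplus\mathcal O_\Gamma^{n-1}$. Moreover $H|_\Gamma$ is ample and globally generated, so its degree is at least the gonality, which exceeds $g_1/2$. Hence $S^j\Omega_X(-4jH)|_\Gamma$ is a sum of line bundles of degree at most $j(2g_1-2)-2jg_1<0$. This proves (1.1.1).

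By Theorem 1.1, any model violating (0.1.1) has $s(f)\le s:=4C$. If the conclusion fails for the genera $g_1,\dots,g_n$, Proposition 2.1 applies. It gives a subspace $U_y\subset T_pB$, of codimension at most $\rho(s)+n-1$, all of whose Kodaira–Spencer classes die at $y$.

Let $\xi=(\xi_1,\dots,\xi_n)\in U_y$, and let $\nu:\Gamma\to Y$ be nonconstant with $\nu^*\kappa(\xi)=0$. Some component $\nu_i:\Gamma\to C_i$ is finite, and $\nu_i^*\xi_i=0$. Taking the trace, we find $\xi_i=0$.

Thus $U_y$ lies in the union of the subspaces $\{\xi_i=0\}$, and hence in one of them. For that index $i$ we get
$$3g_i-3\le\rho(4C)+n-1 .$$
The right hand side depends only on $V$ and $\epsilon$, so this is impossible for $a_0$ large. $\square$

## 4. The proof of Theorem 0.1 under the hypothesis (B).

In this case the trace argument is replaced by a positivity statement, whose proof we postpone to the end of the section.

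**Proposition 4.1.** *There is an integer $\Lambda\geq 2$, depending only on $n$, with the following property. Let $M\subset\mathbf P^N$ be smooth and irreducible of dimension $2n$. Let $b\ge1$ and $e_1,\dots,e_n\ge\Lambda b$ be integers. Choose general forms $F_j$ of degree $e_j$ and $G_{ji}$ of degree $e_j-b$, for $1\le i,j\le n$. Put $Y=M\cap\{F_1=\dots=F_n=0\}$, and let $K$ be the kernel of*
$$T_M|_Y\oplus\mathcal O_Y(b)^n\to\bigoplus_j\mathcal O_Y(e_j),\qquad (w,q)\mapsto\Big(dF_j(w)-\sum_iG_{ji}q_i\Big)_j .$$
*Then $K^*$ is ample.*

Observe that $K$ fits in an exact sequence
$$0\to T_Y\to K\to\mathcal O_Y(b)^n\to0. \tag{4.2}$$
In particular $\Omega_Y$ is ample, and $Y$ contains no rational curves.

We now prove the theorem. Order the degrees so that $a_1\le\dots\le a_c$, and put
$$u=c-n\ge1,\qquad a=a_{u+1},\qquad b=\lfloor a/\Lambda\rfloor .$$
We assume $a_0\ge 8n\Lambda$, so that $b\ge a/(2\Lambda)$.

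Let $B$ be the set of $c$-tuples of forms of degrees $a_1,\dots,a_c$ with the following properties: the first $u$ define a smooth complete intersection $M$, the last $n$ cut out on it a smooth complete intersection $Y$, and $K^*$ is ample for some $G=(G_{ji})$. By Proposition 4.1 and the openness of ampleness, $B$ is a dense open subset of a vector space. By the Lefschetz and Noether–Lefschetz theorems, $\operatorname{Pic}Y=\mathbf Z\cdot\mathcal O_Y(1)$ at a very general point of $B$.

For such a $Y$ we check (1.1.1) with
$$\tau=a_1+\dots+a_{u+1}\le2ua .$$
For the given embedding of $Y$ we have $\omega_i(Y)=\deg Y\cdot\sigma_i(a_1-1,\dots,a_c-1)>0$. Every subset of $\{1,\dots,c\}$ with $n$ elements meets $\{1,\dots,u+1\}$, so $\omega_n(Y)\le\tau\,\omega_{n-1}(Y)$. By Lemma 1.4(ii),
$$H^0(Y,S^j\Omega_Y(-j\tau))=0\quad\text{for all } j\ge1. \tag{4.3}$$

Let $f:X\to V$ be an immersed model of $Y$. Outside a subset of codimension at least two, $Y$ is identified with an open subset of $X$. There $H$ agrees with some $\mathcal O_Y(l)$, and $l\ge1$ because $H$ has two independent sections. A nonzero section of $S^j\Omega_X(-j\tau H)$ would extend to a nonzero section of $S^j\Omega_Y(-j\tau l)$, contradicting (4.3). So (1.1.1) holds.

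By Theorem 1.1, any model violating (0.1.1) has $s(f)\le s:=2Cua$. Since $\dim V=2n$, there is a constant $C'$, depending only on $V$ and $\epsilon$, such that
$$\rho(s)\le C'(ua)^{2n}. \tag{4.4}$$

Suppose that the conclusion fails for the type $(a_1,\dots,a_c)$. Let $p$, $Y=Y_p$ and $U$ be given by Proposition 2.1, and fix $G$ such that $K^*$ is ample. Let $R$ be a space of forms of degree $b$ which maps isomorphically onto the degree $b$ part of the coordinate ring of $Y$.

As $b<a$, the dimension of $R$ is the number of monomials of degree $b$ in $u+2n+1$ variables whose $i$-th exponent is less than $a_i$ for $i\le u$. Put $D=\lfloor a_0/(4\Lambda)\rfloor$, so that $2n\le D<a_1$ and $D\le b/2$. Count only the monomials of degree at most $D$ in the first $u$ variables. Since
$$\binom{u+D}{D}=\prod_{i=1}^D\Big(1+\frac ui\Big)\ge\frac{u^{2n}}{(2n)!}\cdot\frac{D+1}{2n+1},$$
we obtain
$$\dim R\ge\binom{u+D}{D}\frac{(b/2)^{2n}}{(2n)!}\ge\frac{(D+1)\,(ua)^{2n}}{(4\Lambda)^{2n}\,(2n)!\,(2n+1)!}.$$
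By (4.4) we can choose $a_0$, depending only on $V$ and $\epsilon$, so that
$$\dim R>\rho(s)\ge\operatorname{codim}U. \tag{4.5}$$

For $q=(q_1,\dots,q_n)\in R^n$, let $\xi(q)\in T_pB$ be the deformation which fixes the equations of $M$ and moves $F_j$ in the direction $\sum_iG_{ji}q_i$. Compare (4.2) with the normal sequence of $Y$ in $M$. One sees that, up to sign, $\kappa(\xi(q))$ is the image of $q$ under the coboundary map of (4.2).

If this class vanishes on a nonconstant curve $\nu:\Gamma\to Y$, then $\nu^*q$ lifts to a section of $\nu^*K$. That section is zero, because $\nu^*K^*$ is ample. Hence
$$\kappa(\xi(q))\ \text{dies at } y\quad\Longrightarrow\quad q(y)=0. \tag{4.6}$$

By (4.5), for each $i$ there is a nonzero $q_i\in R$ such that $\xi(0,\dots,q_i,\dots,0)\in U$, with $q_i$ in the $i$-th place. Choose a general $y\in Y$, so that $q_i(y)\neq0$ for all $i$. Since $U_y$ has codimension at most $n-1$ in $U$, there are constants $\lambda_i$, not all zero, such that
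$$\xi(\lambda_1q_1,\dots,\lambda_nq_n)\in U_y .$$
By (4.6), $\lambda_iq_i(y)=0$ for all $i$, a contradiction. This proves Theorem 0.1 under the hypothesis (B). $\square$

We still have to establish Proposition 4.1. We adapt the Fermat-type equations and the substitution used by Brotbek and Darondeau [BD] for the cotangent bundle, together with Xie's device of multiplying equations [X].

*Proof of Proposition 4.1.* Let $\mathbb P$ be the bundle of lines in $T_M\oplus\mathcal O_M(b)^n$, which has dimension $5n-1$. For arbitrary $(F,G)$, let $S\subset\mathbb P$ be the closed set of points $(x,[w:q])$ such that
$$F_j(x)=0,\qquad dF_j(w)=\sum_iG_{ji}(x)q_i\qquad(1\le j\le n).$$
For general $(F,G)$ this is the bundle of lines in $K$. Ampleness is an open condition in proper families, flat or not ([L], Theorem 1.2.17). So it suffices to find one pair $(F,G)$ for which $\mathcal O_{\mathbb P}(1)$ is ample on $S$.

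Put
$$m=3n,\qquad\lambda=m^{2n}(m+4)+2,\qquad k=\lambda b,\qquad\Lambda=(\lambda m+1)^2 .$$
The intervals $[t(\lambda m+1)b,\ t(\lambda m+2)b]$, with $t$ an integer, overlap consecutively for $t\ge\lambda m+1$. Hence we can write $e_j=\sum_l(km+\mu_{jl})$ with $b\le\mu_{jl}\le2b$.

Choose linear forms $x_0,\dots,x_{2n}$ with no common zero on $M$. Using multi-indices $I=(I_0,\dots,I_{2n})$, set
$$F_{jl}=\sum_{|I|=m}\alpha_{jlI}\,x^{kI},\qquad G_{jli}=\sum_{|I|=m}\beta_{jliI}\,x^{kI},$$
where $\alpha_{jlI}$ and $\beta_{jliI}$ are general forms on $\mathbf P^N$ of degrees $\mu_{jl}$ and $\mu_{jl}-b$. We take
$$F_j=\prod_lF_{jl},\qquad G_{ji}=\sum_lG_{jli}\prod_{l'\ne l}F_{jl'} .$$

For a nonempty $J\subset\{0,\dots,2n\}$, let $\mathbb P_J\subset \mathbb P$ be the locus where $x_i\neq0$ exactly for $i\in J$. Put $t=|J|-1$, and fix an index $o\in J$. For a form $\varphi$ put
$$\nabla\varphi=x_o\,d\varphi-(\deg\varphi)\,\varphi\,dx_o\in H^0(M,\Omega_M(\deg\varphi+1)).$$
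This operator satisfies the Leibniz rule. To a point $(x,[w:q])\in\mathbb P_J$ we attach the following forms of degree $m$ on $\mathbf P^t$, in variables $(Z_i)_{i\in J}$:
$$P_{jl}=\sum_I\alpha_{jlI}\,x^IZ^I,$$
$$Q_{jl}=\sum_I\Big(x^I\,\nabla\alpha_{jlI}(w)+k\,\alpha_{jlI}\,\nabla(x^I)(w)-x_ox^I\sum_i\beta_{jliI}\,q_i\Big)Z^I .$$
The sums run over the $I$ supported in $J$. The other monomials $x^{kI}$ vanish at $x$ together with their differentials. Hence at the point $z=(x_i^{k-1})_{i\in J}$ we have
$$P_{jl}(z)=F_{jl}(x),\qquad Q_{jl}(z)=\nabla F_{jl}(w)-x_o\sum_iG_{jli}(x)q_i .$$

Call a *selection* a list of $2n$ forms obtained by choosing, for each $j$, either a pair $(P_{jl},Q_{jl})$ or a pair $(P_{jl},P_{jl'})$ with $l\ne l'$. At any point of $S\cap\mathbb P_J$, all the forms of some selection vanish at $z$. Indeed, take the first kind of pair if exactly one factor of $F_j$ vanishes at $x$, and the second kind otherwise.

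**Claim.** *For general $\alpha,\beta$ the following holds at every point of every $\mathbb P_J$. If all the forms of a selection vanish at $z$, then $z$ is an isolated common zero of the first $t$ of them.*

To prove the Claim, fix a point of $\mathbb P_J$ and a selection. The linear map sending $(\alpha,\beta)$ to the selected $2n$-tuple of forms of degree $m$ is surjective. In fact the values $\alpha_{jlI}(x)$ are arbitrary. Once they are fixed, the $\nabla\alpha_{jlI}(w)$ are arbitrary if $w\ne0$, because $\mu_{jl}\ge1$. If $w=0$, then $q\neq0$ and the sums $\sum_i\beta_{jliI}(x)q_i$ are arbitrary.

Vanishing at $z$ imposes $2n$ conditions on such a tuple. If $z$ is not an isolated zero of the first $t$ forms, then one of them vanishes on a positive dimensional component through $z$ of the zero locus of its predecessors. Once the predecessors are fixed, there are finitely many such components. Containing one imposes at least $m+1$ conditions on a form of degree $m$, hence at least $m$ further conditions.

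So the bad $(\alpha,\beta)$ for the given point have codimension at least $2n+m=5n>\dim\mathbb P$. There are finitely many sets $J$ and selections, and the Claim follows.

Now let $\Gamma\to S$ be a morphism from a smooth connected projective curve, with nonconstant projection to $M$. Let $\Delta>0$ and $\theta$ be the degrees of $\mathcal O_M(1)$ and $\mathcal O_{\mathbb P}(1)$ on $\Gamma$. We show that $\theta>\Delta$. Assume the contrary.

The general point of $\Gamma$ maps to one stratum $\mathbb P_J$, and one selection vanishes at $z$ along $\Gamma$. We have $t\ge1$, because $x_0,\dots,x_{2n}$ define a finite morphism on $M$. The $x_i$ with $i\in J$ have no common zero on $\Gamma$, so $z$ defines a morphism $\Gamma\to\mathbf P^t$ of degree $(k-1)\Delta$.

The coefficients of $P_{jl}$ are sections of a line bundle on $\Gamma$ of degree $(\mu_{jl}+m)\Delta$. Those of $Q_{jl}$ are sections of one of degree $(\mu_{jl}+m+1)\Delta+\theta$. So the first $t$ selected forms are sections of line bundles $L_i\boxtimes\mathcal O(m)$ on $\Gamma\times\mathbf P^t$, with
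$$\deg L_i\le(2b+m+2)\Delta\le(m+4)b\Delta .$$

By the Claim, the graph of $z$ is an irreducible component of their common zero locus. In particular none of the $t$ sections is zero, so $\deg L_i\ge0$ and the bundles are nef. Lemma 1.2, with $A$ the hyperplane class of $\mathbf P^t$, gives
$$(k-1)\Delta\le m^{t-1}\sum_{i=1}^t\deg L_i\le m^{2n}(m+4)\,b\Delta=(\lambda-2)\,b\Delta .$$
This contradicts $k=\lambda b$.

Curves contained in the fibres of $\mathbb P\to M$ have $\theta>0=\Delta$. Hence $\mathcal O_{\mathbb P}(1)\otimes\mathcal O_M(-1)$ is nef on $S$. Since $\mathcal O_{\mathbb P}(1)\otimes\mathcal O_M(i)$ is ample for $i\gg0$, it follows that $\mathcal O_{\mathbb P}(1)$ is ample on $S$. $\square$

## 5. The proof of Corollaries 0.2 and 0.3.

*Proof of Corollary 0.2.* A smooth $n$-fold of degree $d$ in $\mathbf P^{2n}$ has $c_n(N)=d^2$ by the self-intersection formula. By Theorem 0.1 it cannot be birational to $Y$.

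Let $X\subset\mathbf P^{2n+1}$ be a smooth model of $Y$ of degree $d$. Projection from a general point gives an immersed model $f:X\to\mathbf P^{2n}$ of the same degree. By the double point formula ([F], §9.3), it has $(d^2-c_n(N_f))/2$ double points. Now apply (0.1.1). $\square$

*Proof of Corollary 0.3.* The variety $Y$ itself embeds in both $\mathbf P^{n+c}$ and $\mathbf P^{2n+1}$. So for $c>n$ the statement follows from Corollary 0.2. Assume $c\le n$, and suppose that $X\subset\mathbf P^{n+c-1}$ is a smooth model of $Y$. Then $E_X$ has rank $c-1$, so $\omega_c(X)=0$.

If $c=n$ and all $a_i>4n^2+1$, then
$$\frac{\omega_n(Y)}{\omega_{n-1}(Y)}=\Big(\sum_i\frac1{a_i-1}\Big)^{-1}>4n .$$
By Lemma 1.4(i), $Y$ has a nonzero symmetric differential of positive degree. By birational invariance, so does $X$. Lemma 1.4(ii) with $\tau=0$ then gives $\omega_n(X)\ge\omega_0(X)>0$, a contradiction.

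If $c=1$, then $X=\mathbf P^n$, whereas $Y$ is of general type.

Finally, let $2\le c<n$. Then $n+c-1\le2n-2$, so $\operatorname{Pic}X=\mathbf Z\cdot H$ by Larsen's theorem [La]. Since $X$ is of general type, $K_X$ is ample. As $K_Y$ is ample too, $X\simeq Y$. This isomorphism identifies the hyperplane classes, because each is the ample generator of the Picard group. Hence $\omega_c(X)=\omega_c(Y)>0$, again a contradiction. $\square$
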